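\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{situation}[theorem]{Situation}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\rR}{\mathrm{R}}
\newcommand{\RE}{\mathscr{RE}}
\newcommand{\dra}{\dashrightarrow}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\trdeg}{trdeg}

\begin{document}

\title{$\rR$-equivalence of varieties and unirational fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

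\begin{abstract}
We prove that if two smooth, projective varieties in characteristic $0$ are isomorphic in the Kahn--Sujatha category, then each is dominated by a tower of fibrations over the other, whose generic fibers become unirational over a field of Laurent series. This reduces the question of whether $\bA^1$-connected varieties are unirational to a specialization problem for constant families. We answer the question affirmatively, in every dimension, for birationally solid varieties and for varieties with a primitive self-map. The general case remains open.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The rationality problem}
Fix an algebraically closed field $k$ of characteristic $0$. A smooth, projective variety $X$ is \emph{universally $\rR$-trivial} if $X(L)/\rR$ is a singleton for every field $L \supseteq k$. By Asok and Morel \cite{AM}, this is the same as being $\bA^1$-connected. There are implications
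\[
\text{stably rational} \implies \text{retract rational} \implies \text{universally $\rR$-trivial},
\]
and a universally $\rR$-trivial variety is rationally connected and has an integral decomposition of the diagonal. Gong, Liang, and Xu \cite{GLX} recently showed that the first implication is strict. Fiammengo and L\"uders \cite{FL} constructed rationally connected varieties which have a decomposition of the diagonal but are not universally $\rR$-trivial.

Whether the second implication is strict is open. The obstruction to retract rationality of Hotchkiss and Stapleton \cite{HS} cannot decide it, since that obstruction vanishes on universally $\rR$-trivial varieties. They point out that even the following is unknown.

\begin{question}[{\cite[\S 1.3]{HS}}]\label{q:main}
Is every universally $\rR$-trivial variety unirational?
\end{question}

The hypothesis provides one chain of rational curves over $k(X)$, joining the generic point to a constant point. Most of this chain may lie in a proper subvariety of $X$. The goal of this paper is to extract global unirational structure from it.

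\subsection{Towers of unirational fibrations}
Let $\RE_k$ be the category of Kahn and Sujatha \cite{KS}. Its objects are the smooth, projective varieties, and
\[
\Mor_{\RE_k}(Y,X) = X(k(Y))/\rR .
\]
Following \cite{HS}, two varieties are \emph{$\rR$-equivalent} if they are isomorphic in $\RE_k$. The universally $\rR$-trivial varieties are those which are $\rR$-equivalent to a point.

\begin{definition}\label{def:tower}
A smooth, projective variety $F$ over a field $L$ is \emph{formally unirational} if $F_{L(\!(t)\!)}$ is unirational over $L(\!(t)\!)$. A \emph{formally unirational tower} over a $k$-variety $Y$ is a variety $T$ with a sequence of dominant rational maps
\[
T = T_m \dra T_{m-1} \dra \cdots \dra T_0 = Y, \qquad m \geq 0,
\]
such that the generic fiber of $T_j \dra T_{j-1}$ is birational to a formally unirational variety over $k(T_{j-1})$.
\end{definition}

Each map in such a tower has a rational section and unirational general fibers.

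\begin{theorem}\label{thm:main}
Let $X$ and $Y$ be smooth, projective varieties over $k$. If $X$ is a retract of $Y$ in $\RE_k$, then $X$ is dominated by a formally unirational tower over $Y$.
\end{theorem}

For comparison, if $X$ is stably birational to $Y$, then $X$ is dominated by some $Y \times \bP^n$.

\begin{corollary}\label{cor:main}
Every universally $\rR$-trivial variety is dominated by a formally unirational tower over $\Spec k$. In particular, Question~\ref{q:main} has an affirmative answer if unirationality of smooth, projective $L$-varieties descends from $L(\!(t)\!)$ to $L$, for each rational function field $L$ over $k$.
\end{corollary}

\subsection{Criteria for unirationality}
The last fibration in the tower comes from a canonical fibration of $X$. This gives unconditional results.

\begin{theorem}\label{thm:criterion}
Let $X$ be a universally $\rR$-trivial variety of dimension $n$. Either $X$ is unirational, or there is a dominant rational map $\pi \colon X \dra B$ such that:
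\begin{enumerate}
\item $2 \leq \dim B \leq n-1$, and the general fiber of $\pi$ is unirational;
\item every dominant rational self-map of $X$ descends to $B$.
\end{enumerate}
In either case, the unirational subvarieties of $X$ of dimension at least $\min(n,3)$ have Zariski dense union.
\end{theorem}

A rationally connected variety is \emph{birationally solid} if it is not birational to a Mori fiber space over a positive-dimensional base. A dominant rational self-map of $X$ is \emph{primitive} if it descends along no dominant map $X \dra B$ with $0 < \dim B < \dim X$.

\begin{corollary}\label{cor:solid}
A universally $\rR$-trivial variety is unirational if it is birationally solid, or if it has a primitive self-map.
\end{corollary}

Universal $\rR$-triviality specializes in smooth, projective families \cite[Lemma 8.2]{HS}. These results therefore apply to every smooth specialization of retract rational varieties.

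For fourfolds, the question reduces to one about surfaces.

\begin{theorem}\label{thm:fourfolds}
If there is a universally $\rR$-trivial variety of dimension at most $4$ over $k$ which is not unirational, then it has dimension $4$, and there is a universally $\rR$-trivial surface over a rational function field $L \supseteq k$ which is not unirational over $L$.
\end{theorem}

\subsection{$\rR$-equivalence and birational equivalence}
By \cite{GLX}, $\rR$-equivalent varieties need not be stably birational. The following result shows that an $\rR$-equivalence which does not come from a birational map forces a self-map to move. Call $X$ \emph{$\rR$-rigid} if no dominant rational self-map of $X$ is $\rR$-equivalent to a different map.

\begin{theorem}\label{thm:rigid}
Let $X$ and $Y$ be smooth, projective varieties.
\begin{enumerate}
\item If $X$ is $\rR$-rigid and is a retract of $Y$ in $\RE_k$, then some smooth, projective birational model of $Y$ has a morphism to $X$ with a rational section.
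\item If $X$ and $Y$ are $\rR$-rigid and $\rR$-equivalent, then they are birational.
\item If $X$ is rationally connected of dimension at least $2$, and the union of its rational surfaces is not Zariski dense, then $X$ is $\rR$-rigid.
\end{enumerate}
\end{theorem}

\begin{remark}[What is not proved]
These results fall short of answering Question~\ref{q:main}, and they do not decide whether universally $\rR$-trivial varieties are retract rational. Remark~\ref{rem:gap} identifies the step which is missing for Question~\ref{q:main}.
\end{remark}

\begin{remark}[Sources of the method]
Composing families of self-maps is the rational analogue of Gromov's composition of sprays \cite{Gr}. See \cite{DKZ} for a recent use of moving birational involutions to construct sprays. Passing from a family of maximal rank to a fibration follows the pattern of the construction of the maximal rationally connected quotient by Campana and by Koll\'ar, Miyaoka, and Mori, cf.\ \cite[IV.4--5]{Ko}. Self-maps with image of minimal dimension are a standard tool in the theory of canonical dimension \cite{KM}. Our contribution is to combine these ideas into an induction along a chain of $\rR$-equivalences.
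\end{remark}

\subsection{Organization of the paper}
In \S\ref{sec:prelim}, we record the facts we need about $\RE_k$ and formal unirationality. In \S\ref{sec:families}, we construct the canonical fibration. In \S\ref{sec:compression}, we prove Theorem~\ref{thm:main}. The remaining results are proved in \S\ref{sec:applications}.

\subsection{Notation and conventions}
Varieties are geometrically integral. A \emph{self-map} is a rational self-map, so the self-maps of $X$ are the points of $X(k(X))$. For a rational map $g$, we write $\Gamma_g$ for the closure of its graph and $[g]$ for its class in $\RE_k$. We use resolution of singularities freely.

\section{Preliminaries}\label{sec:prelim}

\subsection{Composition of $\rR$-equivalence classes}
Over any field of characteristic $0$, Kahn and Sujatha \cite{KS} show that $\rR$-equivalence classes of rational maps between smooth, projective varieties form a category in which birational morphisms are invertible. One has $[g] \circ [f] = [g \circ f]$ when $f$ is dominant or $g$ is a morphism.

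\begin{lemma}\label{lem:compose}
Let $f \colon X \dra Y$ and $g \colon Y \dra Z$ be rational maps of smooth, projective varieties. Then $[g] \circ [f]$ is represented by a map $g * f$ such that
\[
(f, g * f) \colon X \dra Y \times Z
\]
factors through $\Gamma_g$.
\end{lemma}

\begin{proof}
Choose a birational morphism $p \colon Y' \to Y$, with $Y'$ smooth and projective, such that $g' = g \circ p$ is a morphism. The $k(X)$-point $f$ of $Y$ lifts to a point $f'$ of $Y'$. Indeed, since $Y$ is smooth, there is a $k(X)[\![t]\!]$-point through $f$ whose generic point lies where $p$ is an isomorphism, and this arc lifts by properness. Set $g * f = g' \circ f'$. Then
\[
[g] \circ [f] = [g] \circ [p] \circ [f'] = [g' \circ f'],
\]
and $(p,g')$ maps $Y'$ into $\Gamma_g$.
\end{proof}

\subsection{Formal unirationality}

\begin{lemma}\label{lem:formal}
Let $F$ and $V$ be smooth, projective varieties over a field $L \supseteq k$. Suppose that $F_{L(V)}$ is unirational over $L(V)$.
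\begin{enumerate}
\item If $L' \supseteq L$ is a field and $V(L')$ is Zariski dense, then $F_{L'}$ is unirational over $L'$.
\item If $V(L) \neq \emptyset$, then $F$ is formally unirational.
\end{enumerate}
\end{lemma}

\begin{proof}
The hypothesis gives a dominant map $V \times \bA^m \dra V \times F$ over $V$. Over each point of some dense open subset of $V$, it restricts to a dominant map of fibers. This proves (1).

For (2), choose \'etale coordinates centered at an $L$-point of $V$. By Hensel's lemma, every point of $(tL[\![t]\!])^{\dim V}$ lifts to $V$. Hence $V(L(\!(t)\!))$ is Zariski dense, and (1) applies.
\end{proof}

We also use the following theorem.

\begin{theorem}[{\cite{GHS}, \cite[IV.6.10]{Ko}}]\label{thm:ghs}
A smooth, projective, geometrically rationally connected variety over the function field of a $k$-curve has a Zariski dense set of rational points. A smooth, projective variety fibered over a rationally connected base, with rationally connected general fiber, is rationally connected.
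\end{theorem}

\section{Families of self-maps}\label{sec:families}

Throughout this section, $X$ is a smooth, projective variety of dimension $n$, and $K = k(X)$.

\subsection{The field of invariants}

\begin{definition}
A \emph{family of self-maps} of $X$ is a rational map $G \colon X \times \bA^m \dra X$, for some $m \geq 0$, such that
\[
(G, \pr_2) \colon X \times \bA^m \dra X \times \bA^m
\]
is dominant. Its \emph{rank} is the dimension of the image of $\bA^m_K \dra X_K$. We write $\rho(X)$ for the largest rank of a family.
\end{definition}

A dominant self-map is a family with $m = 0$. Two families $G$ and $H$ compose to give the family
\[
(G \circ H)(x,a,b) = G(H(x,b),a).
\]

\begin{definition}
Let $E \subseteq K$ be the subfield of functions $f$ such that, for every family $H$, the function $f(H(x,b))$ is independent of $b$.
\end{definition}

\begin{lemma}\label{lem:invariants}
\begin{enumerate}
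\item The field $E$ is algebraically closed in $K$.
\item For each family $H$, the map $f \mapsto f \circ H$ sends $E$ into $E$.
\item $\trdeg_k E = n - \rho(X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $f \in K$ is algebraic over $E$, then $f \circ H \in K(b)$ is algebraic over $K$, so it lies in $K$. This proves (1).

For (2), let $f \in E$, so that $f \circ H \in K$. For any family $H'$, the function $(f \circ H) \circ H' = f \circ (H \circ H')$ is independent of the parameters. Hence $f \circ H \in E$.

For (3), we work with points in an algebraically closed field $\Omega$ of infinite transcendence degree over $k$. A generic point $x$ of $X$ gives an embedding $K \to \Omega$ with image $k(x)$. For a subfield $M \subseteq K$, write $M|_x$ for its image.

Let $G$ be a family of rank $\rho = \rho(X)$. For a generic point $x$, let $O(x) \subseteq X_\Omega$ be the closure of the image of $a \mapsto G(x,a)$. It is irreducible of dimension $\rho$ and is defined over $k(x)$. Its smallest field of definition over $k$, which is the residue field of its Hilbert point, has the form $E_0|_x$ for a subfield $E_0 \subseteq K$ independent of $x$.

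We claim that $E_0 \subseteq E$. Let $H$ be a family, let $b$ be generic over $k(x)$, and put $x' = H(x,b)$. Then $x'$ is a generic point of $X$. The variety $O(x')$ lies in the closure $O'$ of the image of
\[
(a,b') \mapsto G(H(x,b'),a).
\]
Now $O'$ is irreducible and defined over $k(x)$. Its dimension is the rank of $G \circ H$, which is at most $\rho$. Therefore $O(x') = O'$, and so $E_0|_{x'} \subseteq k(x)$. This says that $f(H(x,b))$ is independent of $b$ for every $f \in E_0$, proving the claim.

Let $a$ be generic over $k(x)$, and put $y = G(x,a)$. Since $y$ lies on the $\rho$-dimensional variety $O(x)$, which is defined over $E_0|_x$,
\[
n = \trdeg_k k(y) \leq \trdeg_k E_0 + \rho \leq \trdeg_k E + \rho .
\]
On the other hand, $E|_y \subseteq k(x)$ by the definition of $E$. Hence
\[
n - \trdeg_k E = \trdeg_{E|_y} k(y) \geq \trdeg_{k(x)} k(x,y) = \rho. \qedhere
\]
\end{proof}

\subsection{The canonical fibration}
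The field $E$ depends only on the birational class of $X$, so we may change the model.

\begin{situation}\label{sit}
Let $B$ be a smooth, projective variety with $k(B) = E$. After replacing $X$ by a smooth, projective birational model, the inclusion $E \subseteq K$ is induced by a morphism $\pi \colon X \to B$. By Lemma~\ref{lem:invariants}, the generic fiber $F$ of $\pi$ is a smooth, projective, geometrically integral $E$-variety of dimension $\rho(X)$. Its function field is $K$.

For a dominant self-map $\sigma$ of $B$, we write $F^\sigma$ for the base change of $F$ along $\sigma^* \colon E \to E$.
\end{situation}

\begin{proposition}\label{prop:fibration}
In Situation~\ref{sit}:
\begin{enumerate}
\item For each family $H$, there is a dominant self-map $\sigma_H$ of $B$ with
\[
\pi(H(x,b)) = \sigma_H(\pi(x)).
\]
\item There is a dominant self-map $\tau$ of $B$ such that $F^\tau$ is unirational over $E(F)$. In particular, the general fiber of $\pi$ is unirational.
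\item Let $h \colon \bP^1_K \to X_K$ be a $K$-morphism such that $h(0)$ is a dominant self-map. Then $\pi \circ h$ is constant, with value $\sigma \circ \pi$ for a dominant self-map $\sigma$ of $B$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) restates Lemma~\ref{lem:invariants}(2).

For (2), take $G$ of rank $\rho(X)$ and put $\tau = \sigma_G$. By (1), the map $\bA^m_K \dra X_K$ defined by $G$ lands in the fiber of $\pi$ over the $K$-point $\tau \circ \pi$. This fiber is $(F^\tau)_K$, which is integral of dimension $\rho(X)$. The image has the same dimension, so it is dense.

For (3), regard $h$ as a rational map $H \colon X \times \bA^1 \dra X$. It is defined at the generic point of $X \times \{0\}$. Its derivative along $X$ is invertible there, because $h(0)$ is dominant and the characteristic is $0$. Thus $H$ is a family of self-maps. By (1), $\pi \circ h$ equals $\sigma_H \circ \pi$ on a dense open subset of $\bP^1_K$, and hence everywhere.
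\end{proof}

\section{Compressions}\label{sec:compression}

Being a retract of $Y$ in $\RE_k$ is not evidently preserved by the induction below. We use a weaker condition which is.

\begin{definition}
A smooth, projective variety $X$ is a \emph{weak retract} of $Y$ if it has a dominant self-map $\varphi$ such that $[\varphi]$ factors through $Y$ in $\RE_k$.
\end{definition}

This condition is birationally invariant. A retract is a weak retract, with $\varphi = \id$.

\subsection{Lowering the dimension}

\begin{proposition}\label{prop:compression}
In Situation~\ref{sit}, suppose that $X$ is a weak retract of $Y$. Then either $Y$ dominates $X$, or there is a smooth, projective variety $X'$ and a morphism $i \colon X' \to X$ such that:
\begin{enumerate}
\item $\dim X' < \dim X$;
\item $\pi \circ i \colon X' \to B$ is dominant;
\item $X'$ is a weak retract of $Y$.
\end{enumerate}
\end{proposition}

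\begin{proof}
Write $[\varphi] = [g] \circ [f]$, with $\varphi$ dominant, $f \colon X \dra Y$, and $g \colon Y \dra X$. By Lemma~\ref{lem:compose}, the image of $g * f$ lies in the closure of the image of $g$. If $g$ is dominant, we are done. Otherwise, $\varphi$ is $\rR$-equivalent to the non-dominant map $g * f$.

Let $\mathscr S$ be the set of self-maps $\psi$ of $X$ satisfying the following two conditions:
\begin{itemize}
\item $[\psi]$ factors through $Y$;
\item $\pi \circ \psi = \sigma \circ \pi$ for some dominant self-map $\sigma$ of $B$.
\end{itemize}
Join $\varphi$ to $g * f$ by a chain of $K$-morphisms $\bP^1_K \to X_K$, and consider the first non-dominant self-map among the successive endpoints. Its predecessor is dominant, so it belongs to $\mathscr S$ by Proposition~\ref{prop:fibration}(3).

Choose $\psi \in \mathscr S$ with image of minimal dimension, and let $\sigma$ be as above. Let $X'$ be a resolution of the closure of the image of $\psi$. Then
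\[
\psi = i \circ r,
\]
where $r \colon X \dra X'$ is dominant and $i \colon X' \to X$ is a morphism. Since $\mathscr S$ contains a non-dominant map, (1) holds. Since $\pi \circ i \circ r = \sigma \circ \pi$, so does (2).

For (3), consider the self-map $\chi = r * i$ of $X'$. We first show that
\begin{equation}\label{eq:over-base}
\pi \circ i \circ \chi = \sigma \circ \pi \circ i .
\end{equation}
The morphism $\pi \times (\pi \circ i) \colon X \times X' \to B \times B$ sends $\Gamma_r$ into $\Gamma_\sigma$. By Lemma~\ref{lem:compose}, $(i,\chi)$ factors through $\Gamma_r$. Hence $(\pi \circ i, \pi \circ i \circ \chi)$ factors through $\Gamma_\sigma$. By (2), its first coordinate sends the generic point of $X'$ to the generic point of $B$, where $\sigma$ is defined. This gives \eqref{eq:over-base}.

Since $r$ is dominant, we may form $\psi' = i \circ \chi \circ r$. We have
\[
[\psi'] = [\psi] \circ [\psi], \qquad \pi \circ \psi' = \sigma^2 \circ \pi,
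\]
so $\psi' \in \mathscr S$. If $\chi$ were not dominant, the image of $\psi'$ would have dimension less than $\dim X'$, contrary to the choice of $\psi$. Thus $\chi$ is dominant.

Finally, $\chi \circ \chi$ is a dominant self-map of $X'$, and its class
\[
[\chi \circ \chi] = [r] \circ [\psi] \circ [i]
\]
factors through $Y$.
\end{proof}

\subsection{Constructing the tower}
Theorem~\ref{thm:main} is a special case of the following result.

\begin{theorem}\label{thm:weak}
If $X$ is a weak retract of $Y$, then $X$ is dominated by a formally unirational tower over $Y$.
\end{theorem}

\begin{proof}
We induct on $\dim X$, and place ourselves in Situation~\ref{sit}. If $Y$ dominates $X$, we take the tower of length $0$. This covers the case $\dim X = 0$.

Otherwise, let $i \colon X' \to X$ be given by Proposition~\ref{prop:compression}. By induction, $X'$ is dominated by a formally unirational tower $T'$ over $Y$. Put $L = k(T')$. The composition
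\[
T' \dra X' \xrightarrow{\ i\ } X \xrightarrow{\ \pi\ } B
\]
is dominant. It therefore makes $L$ an extension of $E$, and the map $T' \dra X$ defines a point of $F(L)$.

Let $\tau$ be as in Proposition~\ref{prop:fibration}(2). Then $(F^\tau)_L$ is unirational over $L(F_L)$. By Lemma~\ref{lem:formal}(2), applied with $V = F_L$, it is formally unirational.

Let $T \dra T'$ be a model of $(F^\tau)_L$ over $k$. Then $T$ is a formally unirational tower over $Y$. It dominates $X$, because the projection $(F^\tau)_L \to F$ is surjective.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
For the first assertion, take $Y = \Spec k$ in Theorem~\ref{thm:main}.

For the second, we show by induction that each $T_j$ is unirational. If $T_{j-1}$ is unirational, embed its function field in a rational function field $L$. The generic fiber of $T_j \dra T_{j-1}$ remains formally unirational over $L$, so it is unirational over $L$ by hypothesis. Hence $T_j$ is unirational.
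\end{proof}

\begin{remark}\label{rem:gap}
The point of $F(L)$ in the proof of Theorem~\ref{thm:weak} may lie in the closed set over which the parametrization of $F^\tau$ degenerates. If it could always be chosen outside that set, then $(F^\tau)_L$ would be unirational, and the induction would answer Question~\ref{q:main}. We can move the point along a formal arc, but in general we do not know how to move it algebraically.
\end{remark}

\section{Unirationality}\label{sec:applications}

\subsection{Restricting to curves}
Over a curve, the difficulty in Remark~\ref{rem:gap} disappears.

\begin{lemma}\label{lem:curves}
In Situation~\ref{sit}, suppose that $X$ is rationally connected.
\begin{enumerate}
\item If $\dim B \geq 1$, then the unirational subvarieties of $X$ of dimension $\rho(X)+1$ have Zariski dense union.
\item If $\dim B \leq 1$, then $X$ is unirational.
\end{enumerate}
\end{lemma}

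\begin{proof}
Let $G$ be a family of rank $\rho(X)$, and put $\tau = \sigma_G$. By the proof of Proposition~\ref{prop:fibration}(2), there is a dense open subset $U \subseteq X$ such that, for every point $x \in U$, the map $G(x,-)$ dominates the fiber of $\pi$ over $\tau(\pi(x))$. If $B$ is a point, this already shows that $X$ is unirational.

Suppose that $\dim B \geq 1$. Choose a dense open subset $B^\circ \subseteq \pi(U)$ on which $\tau$ is a quasi-finite morphism. Shrinking it, we may assume that the fibers of $\pi$ over $B^\circ$ and $\tau(B^\circ)$ are smooth and geometrically rationally connected, and that $\pi$ is smooth along them.

Since $B$ is rationally connected, a general point $b \in B^\circ$ lies on a nonconstant curve $c \colon \bP^1 \to B$. Put $L = k(\bP^1)$. By Theorem~\ref{thm:ghs}, the fiber of $\pi$ over $c \in B(L)$ has an $L$-point in $U$. Hence the fiber over $\tau \circ c \in B(L)$ is unirational over $L$.

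The closure of the image of this fiber in $X$ is a unirational $k$-variety. It has dimension $\rho(X)+1$, since $\tau \circ c$ is nonconstant, and it contains $\pi^{-1}(\tau(b))$. Letting $b$ vary proves (1). If $\dim B = 1$, this subvariety is $X$, which completes the proof of (2).
\end{proof}

\subsection{Weak retracts of a point}

\begin{proposition}\label{prop:point}
In Situation~\ref{sit}, suppose that $X$ is a weak retract of a point, and that $n = \dim X \geq 1$.
\begin{enumerate}
\item $X$ is rationally connected, and $\dim B \leq n-1$.
\item If $\dim B = n-1$, then there is a dominant map $X' \times \bP^1 \dra X$, where $X'$ is a weak retract of a point and $\dim X' = n-1$.
\item The unirational subvarieties of $X$ of dimension at least $\min(n,3)$ have Zariski dense union.
\end{enumerate}
\end{proposition}

\begin{proof}
A formally unirational tower over a point is rationally connected by Theorem~\ref{thm:ghs}. By Theorem~\ref{thm:weak}, so is $X$. A point does not dominate $X$, so Proposition~\ref{prop:compression} gives a weak retract $X'$ of a point with
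\[
\dim B \leq \dim X' \leq n-1.
\]
This proves (1).

If $\dim B = n-1$, then $\dim X' = n-1$. The generic fiber $F$ is a curve of genus $0$ by Proposition~\ref{prop:fibration}(2), and it has a point over $k(X')$. Hence $F_{k(X')} \simeq \bP^1_{k(X')}$, which proves (2).

We prove (3) by induction on $n$. If $\dim B \leq 1$ or $\rho(X) \geq 2$, it follows from Lemma~\ref{lem:curves}. Otherwise, $\dim B = n-1 \geq 2$, and (2) gives a generically finite map $X' \times \bP^1 \dra X$. By induction, the unirational subvarieties $Z \subseteq X'$ of dimension at least $\min(n-1,3)$ have dense union. We take the images of those $Z \times \bP^1$ which meet the locus where the map is defined and quasi-finite.
\end{proof}

In particular, a weak retract of a point of dimension at most $3$ is unirational.

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
We may assume that $n \geq 1$ and that we are in Situation~\ref{sit}. If $X$ is not unirational, then $2 \leq \dim B \leq n-1$ by Lemma~\ref{lem:curves} and Proposition~\ref{prop:point}(1). By Proposition~\ref{prop:fibration}, the general fiber of $\pi$ is unirational and every dominant self-map descends to $B$. The final assertion is Proposition~\ref{prop:point}(3), whose conclusion is birationally invariant.
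\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:solid}]
Suppose that $X$ is not unirational, and let $\pi$ be as in Theorem~\ref{thm:criterion}. Every dominant self-map descends along $\pi$, so none is primitive.

We may assume that $\pi$ is a morphism. Its general fiber is uniruled, so $K_X$ is not pseudoeffective over $B$. By \cite[Corollary 1.3.3]{BCHM}, a minimal model program over $B$ ends with a Mori fiber space. Its base dominates $B$, so $X$ is not birationally solid.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fourfolds}]
Let $X$ be universally $\rR$-trivial, of dimension at most $4$, and not unirational. We may assume that we are in Situation~\ref{sit}. By Proposition~\ref{prop:point}(3), $\dim X = 4$, and the variety $X'$ of Proposition~\ref{prop:compression} is unirational. Proposition~\ref{prop:point}(2) excludes $\dim B = 3$, and Lemma~\ref{lem:curves} excludes $\dim B \leq 1$. Thus $F$ is a geometrically unirational surface.

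Join $\id_X$ to a constant map by a chain of rational curves over $K$, and stop at the first non-dominant endpoint $\psi$. By Proposition~\ref{prop:fibration}(3), $\pi$ is constant on each link up to $\psi$. This part of the chain therefore lies in $F_K$. Hence $\psi$ is a non-dominant self-map of the $E$-variety $F$, and it is $\rR$-equivalent to $\id_F$ over $E$.

Let $C$ be the normalization of the closure of the image of $\psi$ in $F$. Then $F$ is a retract of $C$ in $\RE_E$. Since $F$ dominates $C$, the latter is either $\Spec E$ or a curve of genus $0$.

Embed $k(X')$ in a rational function field $L$ over $k$. Then $E \subseteq L$ and $F(L) \neq \emptyset$. By Lemma~\ref{lem:compose} over $L$, also $C(L) \neq \emptyset$. So $C_L$ is $\Spec L$ or $\bP^1_L$, and its retract $F_L$ is universally $\rR$-trivial. If $F_L$ were unirational over $L$, then $X$ would be unirational over $k$.
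\end{proof}

\subsection{Rigidity}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
For (1), write $[\id_X] = [g] \circ [f]$, with $f \colon X \dra Y$ and $g \colon Y \dra X$. Rigidity gives $g * f = \id_X$. In the notation of the proof of Lemma~\ref{lem:compose}, this says that $f'$ is a rational section of $g' \colon Y' \to X$.

For (2), applying (1) in both directions shows that $\dim X = \dim Y$. The section $f'$ is then dominant, so $g'$ is birational.

For (3), we may assume that we are in Situation~\ref{sit}. If $X$ is not $\rR$-rigid, there is a nonconstant $K$-morphism $h \colon \bP^1_K \to X_K$ with $h(0)$ dominant. By Proposition~\ref{prop:fibration}(3), its image lies in a base change of $F$, so $\rho(X) \geq 1$. By Lemma~\ref{lem:curves}, the unirational subvarieties of $X$ of dimension at least $2$ have dense union. In each of them, the images of general planes under a unirational parametrization are surfaces with dense union. These surfaces are rational by Castelnuovo's theorem.
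\end{proof}

\end{document}
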